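# Existence of vectorial absolute minimisers in the calculus of variations in $L^\infty$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the functional $\|Du\|_{L^\infty}$, for maps from an open subset of $\mathbb R^n$ to $\mathbb R^m$, has an absolute minimiser for all Lipschitz boundary data. This was known only when $\min\{n,m\}=1$. For $n\ge3$ the result holds for every continuous, convex, coercive supremand $H(x,Du)$. For $n=2$ it holds under one further condition, which the standard matrix norms satisfy.

## 1. Introduction

Let $\mathbb M$ be the space of real $m\times n$ matrices, with Euclidean (Frobenius) norm $|P|$ and inner product $P:Q$. Let $\Omega\subsetneq\mathbb R^n$ be open. For $H:\Omega\times\mathbb M\to[0,\infty)$ and open $V\subset\Omega$, put
$$E(u,V)=\operatorname*{ess\,sup}_{x\in V}H(x,Du(x)).$$
A Lipschitz map $u:\mathbb R^n\to\mathbb R^m$ is an *absolute minimiser* in $\Omega$ if
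$$E(u,V)\le E(w,V)$$
for every open $V\subset\Omega$ and every Lipschitz $w$ equal to $u$ outside $V$. A map in $W^{1,\infty}(V)$ that vanishes continuously on $\partial V$ extends by zero to a Lipschitz map. So this is Aronsson's notion, in the stronger form that does not require $V\Subset\Omega$.

### Previous results

In the scalar case with $H=|P|$, Aronsson [A] proved existence and Jensen [J] proved uniqueness. For general supremands, existence is known when $m=1$ or $n=1$. This is due to Barron, Jensen and Wang [BJW], with extensions in [CDP, Ju, AK].

For $n,m\ge2$, existence has remained open, even for $H=|P|$. Carano, Katzourakis and Moser [CKM, §1] record it as an open problem in June 2026. The closest results are these.

- Katzourakis [K] constructed maps that are absolutely minimising with respect to a class of rank-one variations.
- The paper [CKM] gives existence with respect to variations compactly supported in $V$. Its authors point out that their maps are not absolute minimisers.
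- For the related problem of absolutely minimal Lipschitz extension, Naor and Sheffield [NS] treated tree-valued maps. Sheffield and Smart [SS] treated finite graphs and certain smooth maps. Hirn and Le Gruyer [HL] constructed approximate solutions.

### New results

We use two hypotheses.

**(H1)** $H$ is continuous, convex in $P$, and $\inf_xH(x,P)\to\infty$ as $|P|\to\infty$.

**(H2)** For every $x\in\Omega$ and $e\in\mathbb R^n\setminus\{0\}$ there is $\xi\in\mathbb R^n$ with $\xi\cdot e=1$ and $H(x,(Pe)\otimes\xi)\le H(x,P)$ for all $P$.

**Theorem 1.** *Let $n,m\ge2$. Assume (H1), and if $n=2$ assume also (H2). For every Lipschitz $g:\mathbb R^n\to\mathbb R^m$ with $E(g,\Omega)<\infty$, there is an absolute minimiser in $\Omega$ that equals $g$ outside $\Omega$.*

Given (H1), condition (H2) holds whenever $H(x,PO)=H(x,P)$ for all orthogonal $O$. Indeed, for $\xi=e/|e|^2$ we have $(Pe)\otimes\xi=\frac12(P+PO)$ with $O=2e\otimes\xi-\mathrm{Id}$. Thus **Theorem 1 covers the model case $H=|P|$ in all dimensions $n,m\ge 2$**, and likewise all Schatten norms. By duality, (H2) also holds for the operator norm between any two normed spaces and for the entrywise $\ell^p$ norms.

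We do not treat $n=2$ without (H2), or supremands that depend on $u$. We make no claim about uniqueness or further regularity.

As a by-product we answer [NS, Question 2] in finite dimensions.

**Corollary 2.** *Let $n,m\ge2$ and let $Z\subset\mathbb R^n$ be closed and nonempty. Every Lipschitz $f:Z\to\mathbb R^m$ has a Lipschitz extension $u$ with $\operatorname{Lip}(u,V)=\operatorname{Lip}(u,\partial V)$ for all open $V\subset\mathbb R^n\setminus Z$.*

*Proof.* Apply Theorem 1 with $H$ the operator norm and $g$ any Lipschitz extension of $f$. Comparison on $V$ with a Kirszbraun extension of $u|_{\partial V}$ gives $E(u,V)\le\operatorname{Lip}(u,\partial V)$. For $x,y\in V$, split the segment $[x,y]$ at its first and last points on $\partial V$, if there are any. This gives $\operatorname{Lip}(u,V)\le\operatorname{Lip}(u,\partial V)$. The reverse inequality follows from continuity. ∎

### Method

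We start from the idea of Hirn and Le Gruyer [HL]: treat minimisation as a black box, repeatedly replace the map on a subdomain by a minimiser with the same boundary values, and glue. Their procedure terminates because every correction gains a fixed amount, which is why its output is only approximate.

In Section 3 we run the corrections on shrinking domains, with no fixed gain. The scheme can stall only on a domain that carries a minimiser whose energy is locally strictly below the minimal value. In that case we use the slack to build a minimiser that cannot be corrected anywhere.

This second part uses the Baire category method (see [DM]) and the convex integration of Nash and Gromov [N, G]. We insert thin sheets, swept out by curves along which the map is almost maximally stretched. They force any region of improvement to spread through the whole domain, which contradicts minimality.

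## 2. Conventions and standard facts

Fix $\Lambda\ge\operatorname{ess\,sup}|Dg|$ such that $H(x,P)\le E(g,\Omega)$ implies $|P|\le\Lambda$. Let $\mathcal A$ be the set of Lipschitz maps $u$ with $u=g$ outside $\Omega$ and $E(u,\Omega)\le E(g,\Omega)$. These maps satisfy $|Du|\le\Lambda$ a.e. We give $\mathcal A$ the topology of locally uniform convergence.

A *cut-off* is a smooth, compactly supported function with values in $[0,1]$. A perturbation is *small* if it is small in the supremum norm. We write $\mathbb T=\mathbb R/2\pi\mathbb Z$.

**(F1) Gluing.** If $u,w$ are Lipschitz and agree on $\partial V$, then the map equal to $w$ on $V$ and to $u$ elsewhere is Lipschitz. Two Lipschitz maps have the same derivative a.e. on the set where they agree.

**(F2) Semicontinuity.** The functionals $E(\cdot,V)$, and $\int_BH(x,Du)\,dx$ for balls $B\Subset\Omega$, are lower semicontinuous on $\mathcal A$. This follows from convexity and weak convergence of the gradients. By the same argument and the Arzelà–Ascoli theorem, $\mathcal A$ is compact and metrisable.

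**(F3) Selection.** Let $X$ be a manifold. An open subset of $X\times\mathbb R^q$ with nonempty convex fibres has a smooth section. Near a closed set, this section can be chosen to agree with a given smooth local section. Both statements follow from a partition of unity.

**(F4) Connectedness.** In dimension at least two, a connected open set stays connected when a compact convex subset is removed. If the open set is convex, it is the convex hull of what remains.

We also use the basic lemma of convex integration, due to Gromov. The form below is contained in [MDN, Proposition 3.1], after identifying $X$ with $\mathbb R^n$ by a diffeomorphism.

**(F5) Loop lemma.** Let $X\subset\mathbb R^n$ be open and convex, and let $Z\subset X$ be compact. Let $\mathcal O\subset X\times\mathbb R^m$ be open, with connected fibres $\mathcal O_x$. Let $b,\beta:X\to\mathbb R^m$ be smooth, with $\beta(x)\in\mathcal O_x$ and $b(x)\in\operatorname{conv}\mathcal O_x$ for all $x$, and $\beta=b$ near $Z$. Then there is a smooth $\gamma:X\times\mathbb T\to\mathbb R^m$ such that $\gamma(x,\cdot)$ takes values in $\mathcal O_x$, has mean $b(x)$, and is constant for $x$ near $Z$.

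## 3. The correction scheme

An open set $V\subset\Omega$ is a **$t$-set** of $u$ if there is a Lipschitz map $w$, called a *competitor*, with $w=u$ outside $V$ and $E(w,V)\le t$. By (F1), each component of a $t$-set is a $t$-set.

A *bad set* of $u$ is a nonempty connected $t$-set $V$ with $t<E(u,V)$. Passing to components shows that $u$ is an absolute minimiser if and only if it has no bad set.

The following theorem is proved in Sections 4–8.

**Theorem 3.** *Let $u\in\mathcal A$ and let $C\subset\Omega$ be open, connected and nonempty. Put*
$$K=\min\{E(v,C):v\in\mathcal A,\ v=u\text{ outside }C\},$$
*and let $Y$ be the set of minimisers. Suppose some $v\in Y$ satisfies $E(v,B)<K$ for every ball $B\Subset C$. Then some $u^*\in Y$ has no nonempty $t$-set in $C$ for any $t<K$.*

*Proof of Theorem 1.* A *state* is a pair $(u,W)$ with $u\in\mathcal A$ and $W\subset\Omega$ open. Let $\mathcal F(u,W)$ be the set of $v\in\mathcal A$ such that $v=u$ outside $W$ and $E(v,C)\le E(u,C)$ for every component $C$ of $W$. This set is nonempty and compact.

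Write $(u',W')\preceq(u,W)$ if $W'\subset W$ and $u'\in\mathcal F(u,W)$. By (F1) this implies $\mathcal F(u',W')\subset\mathcal F(u,W)$, so $\preceq$ is a preorder. Call $(u,W)$ *admissible* if every bad set of every member of $\mathcal F(u,W)$ lies in $W$. The state $(g,\Omega)$ is admissible.

Given a chain of admissible states $(u_i,W_i)$, choose $u\in\bigcap_i\mathcal F(u_i,W_i)$ by compactness, and let $W$ be the interior of $\bigcap_iW_i$. Then $(u,W)$ is a lower bound. It is admissible because bad sets are open. By Zorn's lemma there is an admissible $(u,W)$ such that every admissible $(u',W')\preceq(u,W)$ has $W'=W$.

It suffices to show that $W=\emptyset$. Suppose not. Let $C$ be a component of $W$, and define $K$ and $Y$ as in Theorem 3. Let $O$ be the union of all balls $B\subset C$ such that $E(v,B)<K$ for some $v\in Y$. Define a new state $(u',W')$ as follows.

*Case 1: $O\ne C$.* Take any $u'\in Y$ and put $W'=(W\setminus C)\cup O$.

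*Case 2: $O=C$.* Cover $C$ by balls $B_i$, $i\ge1$, with $E(v_i,B_i)<K$ and $v_i\in Y$. By convexity, $\sum2^{-i}v_i$ lies in $Y$ and has energy less than $K$ on every $B_i$. So Theorem 3 applies. Put $u'=u^*$ and $W'=W\setminus C$.

In both cases $(u',W')\preceq(u,W)$ and $W'\ne W$. We reach a contradiction by showing that $(u',W')$ is admissible.

Let $V$ be a bad set of some $v\in\mathcal F(u',W')$. Then $V\subset W$. Since $V$ is connected, either $V\subset W\setminus C\subset W'$ or $V\subset C$. Suppose $V\subset C$, and let $\tilde v$ equal $v$ on $C$ and $u$ elsewhere. We have $E(v,C)\le E(u',C)=K$. Hence $\tilde v\in Y$, and $V$ is a $t$-set of $\tilde v$ for some $t<K$.

In Case 1 the corresponding competitor lies in $Y$, so $V\subset O\subset W'$. In Case 2 we have $\tilde v=u^*$, so no such $V$ exists. ∎

## 4. Properties of $t$-sets

From now on $C,K,Y$ are as in Theorem 3, $0\le t<K$, and all $t$-sets are subsets of $C$. Let
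$$S=\{v\in Y:\ v\text{ is smooth in }C\text{ and }H(x,Dv(x))<K\text{ for all }x\in C\}.$$

**Lemma 4.** *$S$ is nonempty.*

*Proof.* Let $v$ be as in Theorem 3. There is a continuous $\kappa>0$ on $C$ with $H(x,Dv)\le K-3\kappa(x)$ a.e. Choose a continuous $d$ with $0<d(x)\le\min\{1,\operatorname{dist}(x,\partial C)\}$ such that
$$|H(x,P)-H(x,Q)|\le\kappa(x)\quad\text{if }|P|\le\Lambda,\ |P-Q|\le d(x).$$
Take a locally finite partition of unity $\chi_i\in C_c^\infty(C)$, $i\ge1$. By Jensen's inequality and the continuity of $H$, a fine enough mollification $v_i$ of $v$ satisfies
$$H(x,Dv_i)\le K-2\kappa,\qquad(1+|D\chi_i|)\,|v_i-v|\le2^{-i}d\qquad\text{on }\operatorname{supp}\chi_i.$$
Put $\tilde v=\sum\chi_iv_i$ in $C$ and $\tilde v=v$ elsewhere. Then $|\tilde v-v|\le d$. Since $\sum D\chi_i=0$, also $|D\tilde v-\sum\chi_iDv_i|\le d$. Hence $\tilde v$ is Lipschitz and $H(x,D\tilde v)\le K-\kappa$ in $C$. ∎

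**Lemma 5 (limits).** *Let $u_j\to u$ in $\mathcal A$, and let $V_j$ be a $t$-set of $u_j$. Along a subsequence, $d_j=\operatorname{dist}(\cdot,\mathbb R^n\setminus V_j)$ converges locally uniformly to some $d$, and $V=\{d>0\}$ is a $t$-set of $u$. Along this subsequence, $|V\cap G|\le\liminf|V_j\cap G|$ for every ball $G$. If $V_j\supset B(x_j,r)$ and $x_j\to x$, then $V\supset B(x,r)$.*

*Proof.* We may assume that $d_j\to d$ and that the competitors $w_j\in\mathcal A$ converge to some $w$. Since $|w_j-u_j|\le2\Lambda d_j$, we have $w=u$ outside $V$. Every compact subset of $V$ lies in $V_j$ for large $j$. This gives the measure inequality and, by (F2), $E(w,V)\le t$. Finally, $d_j(x_j)\ge r$ implies $d(x)\ge r$, and $d$ is $1$-Lipschitz. ∎

The next lemma is a density estimate of De Giorgi type.

**Lemma 6 (thickness).** *For every $\delta>0$ there is $c=c(\delta,n,\Lambda)>0$ with the following property. Let $V$ be open, and let $\phi$ be a Lipschitz map with $|D\phi|\le2\Lambda$ that vanishes outside $V$. Suppose that $x\in\overline V$, $|N|=1$, and*
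$$N:D\phi\ge\delta\quad\text{a.e. in }V\cap B(x,r).$$
*Then $V\cap B(x,r)$ contains a ball of radius $cr$.*

*Proof.* Either $B(x,r/2)\subset V$, or $B(x,r/2)$ meets $\partial V$. So, after halving $r$, we may assume $x\in\partial V$. For $0<\rho\le r$ put
$$\mu(\rho)=|V\cap B(x,\rho)|>0,\qquad d(\rho)=\max_{\partial B(x,\rho)}\operatorname{dist}(\cdot,\mathbb R^n\setminus V)\le\rho.$$
The set $V\cap B(x,\rho)$ contains a ball of radius $d(\rho)/2$, so $d\le c_n\mu^{1/n}$. The divergence theorem gives
$$\delta\mu(\rho)\le\int_{\partial B(x,\rho)}|\phi|\le2\Lambda\,d(\rho)\,\mathcal H^{n-1}\big(V\cap\partial B(x,\rho)\big).\tag{1}$$
The last factor equals $\mu'(\rho)$ for a.e. $\rho$. Therefore $(\mu^{1/n})'\ge\delta/(2n\Lambda c_n)$, and so $\mu(r)\ge c'r^n$. Now (1) at $\rho=r$ gives $d(r)\ge c''r$. ∎

Write $x=(s,y)\in\mathbb R\times\mathbb R^{n-1}$, and let $I$ denote a compact interval. Define
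$$A_t(x)=\{Pe_1:H(x,P)\le t\}\subset\mathbb R^m.$$
These sets are compact, convex, possibly empty, and uniformly bounded, and $x\mapsto A_t(x)$ has closed graph. So if $v$ is $C^1$ near $x^*$ and $\partial_sv(x^*)\notin A_t(x^*)$, there are a unit vector $\lambda$ and $\delta>0$ such that, for all $x$ near $x^*$,
$$\lambda\cdot(\partial_sv(x)-a)\ge\delta\quad\text{for all }a\in A_t(x).\tag{2}$$

**Lemma 7 (sweeping).** *Let $\Gamma\subset\mathbb R^{n-1}$ be compact and connected, with $I\times\Gamma\subset C$. Let $v$ be Lipschitz and $C^1$ in $C$, with $\partial_sv(x)\notin A_t(x)$ on $I\times\Gamma$. If a $t$-set $V$ of $v$ meets $I\times\Gamma$ but not $\partial I\times\Gamma$, then it meets $I\times\{y\}$ for every $y\in\Gamma$.*

*Proof.* By compactness there are $\delta,\tau>0$ such that, for each $x^*\in I\times\Gamma$, inequality (2) holds on $B(x^*,2\tau)$ with some $\lambda=\lambda(x^*)$. Let $w$ be a competitor and put $\phi=v-w$.

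Suppose $V$ meets $I\times\{y\}$, where $y\in\Gamma$. Let $(s_0,s_1)\times\{y\}$ be a component of the intersection. Then $\phi$ vanishes at both of its ends. With $\lambda=\lambda(s_0,y)$, we have $\partial_s(\lambda\cdot\phi)\ge\delta$ a.e. in $V\cap B((s_0,y),2\tau)$. By Fubini's theorem and continuity,
$$\lambda\cdot\phi(s,y)\ge\delta(s-s_0)\quad\text{for }s_0\le s\le\min\{s_1,s_0+\tau\}.$$
Hence $s_1>s_0+\tau$, and $\max_{s\in I}|\phi(s,y)|\ge\delta\tau$.

If $V$ misses $I\times\{y\}$, this maximum is $0$. The maximum is continuous in $y$ and $\Gamma$ is connected, so the lemma follows. ∎

Lemma 7 uses only (H1), so it remains valid after a change of variables.

## 5. Prescribing the gradient along a path

The next lemma is in the spirit of Whitney's function that is not constant on a connected set of critical points [W]. We need it in two settings.

- **(a)** Here $x=y\in\mathbb R^d$ with $d=n\ge2$, and $I\times\Gamma$ just means $\Gamma$.
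- **(b)** Here $x=(s,y)\in\mathbb R\times\mathbb R^d$ with $d=n-1\ge2$.

Fix open sets $D_0,D_1\subset\mathbb R^d$. A *link* is the image of a path from a point of $D_0$ to a point of $D_1$. We write $[0,M]$ for the segment from $0$ to $M$ in $\mathbb M$.

**Lemma 8.** *Let $U$ be an open set containing $I\times\Gamma$ for some link $\Gamma$. Let $M:U\to\mathbb M$ be smooth and bounded, with $Me_1=0$ in setting (b). For every $\varepsilon>0$ there are $\psi\in C_c^\infty(U;\mathbb R^m)$, vanishing wherever $M$ does, and a link $\Gamma'$ with $I\times\Gamma'\subset U$, such that*
$$|\psi|<\varepsilon\ \text{ and }\ \operatorname{dist}(D\psi(x),[0,M(x)])<\varepsilon\ \text{ on }U,\qquad|D\psi-M|<\varepsilon\ \text{ on }I\times\Gamma'.$$

*Proof.* Choose a smooth $\sigma:\mathbb R\to\mathbb R$ that vanishes near the integers and satisfies $\sigma(\tau+1)=-\sigma(\tau)$, $0\le\sigma\le2$ on $[0,1]$, and $\int_0^1\sigma=1$. Put
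$$\omega(z_1,z_2)=\int_0^{z_1}\big(1-|\sigma(\tau)|+\sigma(\tau)\cos\pi z_2\big)\,d\tau.$$
This function is smooth and $2$-periodic in each variable, and $|\partial_1\omega|\le3$. The bricks $[j,j+1]\times[j',j'+2]$, with integers $j\equiv j'\pmod2$, tile the plane. On their boundaries $\partial_1\omega=1$.

*One step.* Let $U'\supset I\times\Gamma$ be open and let $b:U'\to\mathbb R^m$ be smooth. Take two different coordinates $y_i,y_j$, and a cut-off $\chi$ in $U'$ equal to $1$ near $I\times\Gamma$. Put
$$\varphi=h^2\,\chi\,\omega(y_i/h^2,\,y_j/h)\,b.$$
As $h\to0$,
$$\varphi=O(h^2),\qquad D\varphi=\chi\,(\partial_1\omega)\,b\otimes\nabla y_i+O(h).$$
The factor $\partial_1\omega$ equals $1$ on the product of $\mathbb R^{d-2}$ with the edges of a planar tiling by $h^2\times2h$ rectangles. For small $h$ this set contains a link $\Gamma'$ so close to $\Gamma$ that $\chi=1$ on $I\times\Gamma'$. Thus $D\varphi=b\otimes\nabla y_i+O(h)$ on $I\times\Gamma'$, and $|D\varphi|\le3|b|+O(h)$ everywhere.

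*Iteration.* Take an integer $q>8\sup|M|/\varepsilon$ and write $M=M_1+\dots+M_{dq}$. Each $M_l$ is obtained by keeping one $y$-column of $M/q$ and setting the others to zero, the columns being taken cyclically. Then $|M_l|\le\varepsilon/8$, and each partial sum $\Sigma_l=M_1+\dots+M_l$ is within $\varepsilon/8$ of $[0,M]$.

Start with $\psi_0=0$ and $\Gamma_0=\Gamma$. Suppose that
$$I\times\Gamma_l\subset U_l:=\{x\in U:|D\psi_l-\Sigma_l|<\varepsilon/4\}.$$
Apply the step above in $U_l$ with $b\otimes\nabla y_i=M_{l+1}$, and put $\psi_{l+1}=\psi_l+\varphi$. The support of $\chi$ is a compact subset of $U_l$. So for small $h$ the new link satisfies $I\times\Gamma_{l+1}\subset U_{l+1}$. We may also require $|\varphi|<\varepsilon/(dq)$ and $|D\varphi|\le\varepsilon/2$.

On $\operatorname{supp}\chi$ we then have $|D\psi_{l+1}-\Sigma_l|<3\varepsilon/4$, and elsewhere nothing changes. So $\operatorname{dist}(D\psi_{l+1},[0,M])<\varepsilon$ on $U$, by induction. Take $\psi=\psi_{dq}$. ∎

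## 6. Forcing a $t$-set to reach a distant point

**Proposition 9.** *Let $v\in S$. Let $C'\subset C$ be a connected open set containing $0$ and a point $p\ne0$. Let $B$ be a ball centred at $p$, and let $G$ be a neighbourhood of $0$. Assume that $P_1=Dv(0)$ satisfies $P_1e_1\notin A_t(0)$. If $n=2$, assume also that $P_1=(P_1e_1)\otimes\xi_0$, where $\xi_0$ is given by (H2) for $x=0$, $e=e_1$.*

*Then there are $r_0>0$ and maps $v_j\in S$, with $v_j-v\in C_c^\infty(C')$ and $v_j\to v$ uniformly, such that every $t$-set of $v_j$ containing $B$ also contains a ball of radius $r_0$ lying in $G$.*

*Proof.* **Step 1: geometry.** Shrink $G$ to a ball about $0$ in $C'\setminus\{p\}$ on which (2) holds with fixed $\lambda$ and $\delta$. For $n=2$, Step 2 imposes one more smallness condition on $G$, depending only on $v$.

Let $I=[-\ell,\ell]$, and let $J\subset\mathbb R^{n-1}$ be a closed ball with $0\in\partial J$. Choose them so that $R=I\times J\subset G$. Let $J_0$ be the closed ball concentric with $J$ and of half the radius. Put
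$$F=(\partial I\times J)\cup(I\times J_0).$$
Then $0\in\partial R\setminus F$.

Since $C'\setminus R$ is connected, there is a connected open $U_*\Subset C'\setminus F$ that contains $0$ and $p$ and has $U_*\setminus R$ connected. To obtain it, take a small ball about $0$ together with a thin neighbourhood of a path in $C'\setminus R$ from that ball to $p$. Let $F^+$ be the closed $\rho$-neighbourhood of $F$, with $\rho>0$ so small that $F^+\subset G\setminus\overline{U_*}$.

We shall construct $v_j$ so that
$$v_j=v\text{ on }F^+,\quad\text{and every }t\text{-set of }v_j\text{ containing }B\text{ meets }F.\tag{3}$$
This suffices. If such a $t$-set contains $x\in F$, then Lemma 6 applies on $B(x,\rho)$ with $N=\lambda\otimes e_1$, and gives the conclusion with $r_0=c\rho$.

**Step 2: preparation.** We choose $v'\in S$ arbitrarily close to $v$, and a diffeomorphism $\Phi$ of $\mathbb R^n$ with $\Phi(0)\in B$. Both $v'-v$ and $\Phi-\mathrm{id}$ will have compact support in $U_*$. For $n\ge3$, take $v'=v$ and any such $\Phi$, which exists because $U_*$ is connected.

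Now let $n=2$. Applying (H2) twice, the second time with $e\perp\xi$, gives $H(x,0)\le H(x,P)$. Hence $H(x,\tau P)\le H(x,P)$ for $0\le\tau\le1$.

Call a triple $(x,Q,e)$ with $e\neq 0$ *good* if there is $\xi$ with $\xi\cdot e=1$ such that
$$H\big(x,\,Q+(Pe-Qe)\otimes\xi\big)<K\quad\text{whenever }H(x,P)\le t.\tag{4}$$
This is an open condition. By (H2), all triples $(x,0,e)$ and $(0,\tau P_1,e_1)$ are good. We shall arrange that
$$\big(\Phi(x),\,Dv'(\Phi(x)),\,\partial_s\Phi(x)\big)\text{ is good for all }x\in R.\tag{5}$$

Choose $\varepsilon_0>0$ with $H(0,(1+\varepsilon_0)P_1)<K$. There is $\kappa>0$ such that $H(x,Q)<K$ and $(x,Q,e_1)$ is good whenever $|x|<\kappa$ and $Q$ is within $\kappa$ of $[0,(1+\varepsilon_0)P_1]$. In Step 1 we take $G\subset B(0,\kappa)$ so small that $|Dv-P_1|<\kappa/2$ on $G$.

Choose $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta'(0)=1$ and $-\varepsilon_0\le\zeta'\le1$. Let $\chi$ be a cut-off in $U_*\cap G$ equal to $1$ near $0$. Put
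$$\hat v(x)=v(x)-h\,\chi(x)\,\zeta(\xi_0\cdot x/h)\,P_1e_1.$$
Then $D\hat v=Dv-\chi\zeta'P_1+O(h)$ and $D\hat v(0)=0$. For small $h$, we have $\hat v\in S$, and $(x,D\hat v(x),e_1)$ is good for all $x\in R$.

By compactness there is $\kappa'>0$ such that $(x,Q,e)$ is good for every $e\ne0$ whenever $x\in U_*$ and $|Q|<\kappa'$. Let $B'\subset U_*$ be a ball about $0$ on which $|D\hat v|<\kappa'/2$. Apply Lemma 8 in setting (a) with
$$U=U_*\setminus R,\qquad M=-D\hat v,\qquad D_0=B',\qquad D_1=B,$$
and put $v'=\hat v+\psi$. Then $Dv'$ is within $\varepsilon$ of $[0,D\hat v]$. For small $\varepsilon$ we get $v'\in S$ and $|Dv'|<\kappa'$ on $B'\cup\Gamma'$.

So $|Dv'|<\kappa'$ on a connected open set $U'\subset U_*$ that contains $0$ and meets $B$. Choose $\Phi$ compactly supported in $U'$ with $\Phi(0)\in B$. If $x\in R\cap U'$, then $\Phi(x)\in U'$, and (5) holds. If $x\in R\setminus U'$, then $\Phi=\mathrm{id}$ and $v'=\hat v$ near $x$, and (5) holds again.

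**Step 3: change of variables.** For the rest of the proof, replace $v$, $H(x,P)$ and $B$ by
$$v'\circ\Phi,\qquad H\big(\Phi(x),P\,D\Phi(x)^{-1}\big),\qquad\Phi^{-1}(B).$$
This preserves (H1), $C$ and $C'$, and transforms $t$-sets into $t$-sets. It changes nothing near $F^+$. Now $B$ is an open set containing $0$. For $n=2$, condition (5) says that $(x,Dv(x),e_1)$ is good for all $x\in R$; the vector $\xi$ in (4) becomes $D\Phi^{T}\xi$.

Take $D_0=\operatorname{int}J_0$ and $D_1=\{y:(0,y)\in B\}$. It remains to find an arbitrarily small $\psi\in C_c^\infty(C')$ vanishing on $F^+$, and a link $\Gamma\subset J$, such that
$$H(x,D(v+\psi))<K\ \text{ in }C,\qquad\partial_s(v+\psi)(x)\notin A_t(x)\ \text{ on }I\times\Gamma.\tag{6}$$
Indeed, a $t$-set of $v+\psi$ containing $B$ meets $I\times\Gamma$. By Lemma 7 it then meets $\partial I\times\Gamma$ or $I\times J_0$, so it meets $F$. Undoing the change of variables gives (3).

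**Step 4: loops.** Let $X\Subset C'$ be a small open convex neighbourhood of $R$, and let $R'\subset X$ be a compact neighbourhood of $R$. For $n\ge3$ put
$$A^+(x)=\{Pe_1:H(x,P)<K\}.$$
For $n=2$, (F3) gives $\xi=(1,\mu)$, with $\mu\in C_c^\infty(\mathbb R^2)$, such that $\xi(x)$ satisfies (4) for $(x,Dv(x),e_1)$ at all $x\in X$. In this case put
$$A^+(x)=\{a:H(x,\,Dv(x)+(a-\partial_sv(x))\otimes\xi(x))<K\}.$$

In both cases $\{(x,a):x\in X,\ a\in A^+(x)\}$ is open, and $A^+(x)$ is a convex set containing $A_t(x)$ and $\partial_sv(x)$. By (F4), the set $A^+(x)\setminus A_t(x)$ is connected and has convex hull $A^+(x)$. This is where $m\ge2$ is essential.

By (F3) there is a smooth $\beta(x)\in A^+(x)$ with $\lambda\cdot\beta(x)>\lambda\cdot a$ for all $a\in A_t(x)$. By (2) we can take $\beta=\partial_sv$ near $F^+\cap R'$. Now (F5) gives smooth loops
$$\gamma(x,\cdot):\mathbb T\to A^+(x)\setminus A_t(x)$$
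with mean $\partial_sv(x)$, which are constant for $x$ near $F^+\cap R'$.

**Step 5: proof of (6) for $n=2$.** Solve the transport equation $\partial_yf=\mu\,\partial_sf$ with $f(s,0)=s$. Each $f(\cdot,y)$ is the inverse of a flow map of $ds/dy=-\mu$. Hence $\partial_sf>0$ and $\nabla f=(\partial_sf)\,\xi$. Let $\chi$ be a cut-off in $\operatorname{int}R'$ equal to $1$ on $R$, and put
$$\psi(x)=\frac{\chi(x)}{k\,\partial_sf(x)}\int_0^{kf(x)}\big(\gamma(x,\theta)-\partial_sv(x)\big)\,d\theta.$$
This map vanishes on $F^+$. The integral is periodic in its upper limit, so $\psi=O(1/k)$ and
$$D(v+\psi)=Dv+\chi\,\big(\gamma(x,kf)-\partial_sv\big)\otimes\xi+O(1/k).$$
By convexity and compactness, (6) holds with $\Gamma=J$ for large $k$.

**Step 6: proof of (6) for $n\ge3$.** We split the loop into many small oscillations in $s$. After each one, Lemma 8 repairs the $y$-derivatives along a new link.

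Apply (F3) to the last $n-1$ columns. This gives a smooth $P:X\times\mathbb T\to\mathbb M$ with $Pe_1=\gamma$ and $H(x,P(x,\theta))<K$, such that $P(x,\theta)=Dv(x)$ for $x\in F^+\cap R'$. Let $\mathcal C(x)$ be the convex hull of $\{Dv(x)\}\cup P(x,\mathbb T)$. By convexity and compactness there is $\kappa>0$ such that, for $x\in R'$,
$$\operatorname{dist}(Q,\mathcal C(x))<\kappa\ \Rightarrow\ H(x,Q)<K,\qquad\operatorname{dist}(Q,P(x,\mathbb T))<\kappa\ \Rightarrow\ Qe_1\notin A_t(x).\tag{7}$$

Choose $\alpha>0$ such that $|P(x,\theta)-P(x,\theta')|\le\kappa/4$ for $x\in R'$ and $|\theta-\theta'|\le2\alpha$. Define the averaging operator
$$(TP)(x,\theta)=\frac1{2\pi}\int_0^{2\pi}P(x,\theta+\alpha\sin\tau)\,d\tau.$$
It multiplies each nonconstant Fourier mode by a number of modulus less than $1$. Since $P$ is smooth, $T^LP$ converges to the $\theta$-mean of $P$ uniformly on $R'\times\mathbb T$. Fix $L$ with $|(T^LP)e_1-\partial_sv|<\kappa/4$ there.

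Put $Q_i=T^{L-i}P$ for $0\le i\le L$. Each $Q_i(x,\cdot)$ takes values in $\mathcal C(x)$ and satisfies the same oscillation bound as $P$. It is identically $Dv(x)$ for $x\in F^+\cap R'$.

Let $U=I'\times\operatorname{int}J\subset R'$, where $I'\supset I$ is an open interval. For $i=0,\dots,L$ we construct an arbitrarily small $\psi_i\in C_c^\infty(U)$ vanishing on $F^+$, a smooth function $\theta_i(s)$, and a link $\Gamma_i$. They will satisfy $H(x,D(v+\psi_i))<K$ and
$$I\times\Gamma_i\subset U_i:=\{x\in U:|D(v+\psi_i)(x)-Q_i(x,\theta_i(s))|<\kappa/2\}.$$
For a matrix $\Delta$, let $\Delta^\flat$ denote $\Delta$ with its first column set to zero.

For $i=0$, take $\theta_0=0$. Apply Lemma 8 in setting (b) on $U$, with $M=(Q_0(x,0)-Dv(x))^\flat$ and $\varepsilon<\kappa/4$. The deleted column has norm less than $\kappa/4$. So $D(v+\psi_0)$ is within $\kappa/2$ of $\mathcal C(x)$ on $U$, and within $\kappa/2$ of $Q_0(x,0)$ on $I\times\Gamma_0$.

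To pass from $i$ to $i+1$, put
$$\Delta(x,\tau)=Q_{i+1}(x,\theta_i(s)+\alpha\sin\tau)-Q_i(x,\theta_i(s)).$$
This has mean zero in $\tau$, has norm at most $\kappa/4$, and vanishes for $x\in F^+\cap R'$. Let $\chi$ be a cut-off in $U_i$ equal to $1$ on an open set $U'\supset I\times\Gamma_i$. First add to $\psi_i$ the map
$$\frac{\chi(x)}k\int_0^{ks}\Delta(x,\tau)e_1\,d\tau,$$
with $k$ large. Then, with $k$ fixed, add the map given by Lemma 8 on $U'$ for $M(x)=\Delta(x,ks)^\flat$ and small $\varepsilon$. Call the result $\psi_{i+1}$, and call the new link $\Gamma_{i+1}$. Put $\theta_{i+1}(s)=\theta_i(s)+\alpha\sin ks$.

The gradient changes only on $\operatorname{supp}\chi$. Up to an error of size $O(1/k)+\varepsilon$, the change is
$$\chi\,(\Delta e_1)\otimes e_1+\nu\,\Delta^\flat,\qquad\Delta=\Delta(x,ks),$$
where $\nu=\nu(x)\in[0,1]$, and $\chi=\nu=1$ on $I\times\Gamma_{i+1}$. This matrix has norm at most $\kappa/4$. So on $\operatorname{supp}\chi$ the new gradient is within $\kappa$ of $\mathcal C(x)$, and $H<K$ by (7).

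On $I\times\Gamma_{i+1}$ the displayed matrix is exactly $Q_{i+1}(x,\theta_{i+1})-Q_i(x,\theta_i)$. Since $\operatorname{supp}\chi$ is a compact subset of $U_i$, we get $I\times\Gamma_{i+1}\subset U_{i+1}$ for large $k$ and small $\varepsilon$. This completes the induction.

Finally $Q_L=P$, so (7) gives (6) with $\psi=\psi_L$ and $\Gamma=\Gamma_L$. ∎

## 7. Forcing a definite density

The radius $r_0$ in Proposition 9 is not controlled. We now turn it into a uniform lower bound on density.

Fix $t<K$ and a ball $B_0\Subset C$, and put $t'=(t+K)/2$. There is $\delta>0$ with the following property. If $x_0\in B_0$ and $t'\le H(x_0,P_*)\le K$, then there is $N$ with $|N|=1$ such that
$$N:(Q-P)\ge\delta\quad\text{whenever }|Q-P_*|\le\delta,\ x\in B_0,\ |x-x_0|\le\delta,\ H(x,P)\le t.\tag{8}$$
Indeed, by uniform continuity, for small $\delta$ all such $P$ lie in the convex set $\{H(x_0,\cdot)\le(t+t')/2\}$, and $P_*$ has distance at least $2\delta$ from that set. Separation gives $N$.

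Let $c$ be the constant of Lemma 6 for this $\delta$, and put
$$\eta=\eta(t,B_0)=\tfrac12(c/4)^n.$$

**Proposition 10.** *Let $v\in S$ and let $G=B(x_0,r)\subset B_0$ satisfy*
$$r\le\delta,\qquad H(x_0,Dv(x_0))>t',\qquad|Dv-Dv(x_0)|\le\delta/2\ \text{ on }G.\tag{9}$$
*Let $C'\subset C$ be a connected open set containing $\overline G$ and a point $p\ne x_0$, and let $B$ be a ball centred at $p$. Then there are maps $v'\in S$ arbitrarily close to $v$, with $v'-v\in C_c^\infty(C')$, such that*
$$\text{every }t\text{-set }V\supset B\text{ of }v'\text{ satisfies }|V\cap G|>\eta|G|.\tag{10}$$

*Proof.* Translate so that $x_0=0$, and put $P_0=Dv(0)$. The set $\{Pe_1:H(0,P)<K\}$ is nonempty and open, and $A_{t'}(0)$ is a compact subset of it. So there is $P_1$ with $H(0,P_1)<K$ and $P_1e_1\notin A_{t'}(0)$. If $n=2$, replace $P_1$ by $(P_1e_1)\otimes\xi_0$; by (H2), both properties persist.

Both $P_0$ and $P_1$ lie in the open set $\{t'<H(0,\cdot)<K\}$, which is connected by (F4). Choose a smooth path $P(\tau)$ in this set, equal to $P_0$ for $\tau\le1$ and to $P_1$ for $\tau\ge2$. Put
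$$\hat v(x)=v(x)+\big(P(-\varepsilon\log|x|)-P_0\big)x.$$
The perturbation is smooth and supported in $\{|x|\le e^{-1/\varepsilon}\}$. We have $D\hat v(0)=P_1$ and
$$D\hat v(x)=P(-\varepsilon\log|x|)+(Dv(x)-P_0)+O(\varepsilon).$$
For small $\varepsilon$, the map $\hat v$ lies in $S$ and is as close to $v$ as we wish.

Fix $\theta\in(0,1/4)$ with $2\Lambda(2\theta)^n<\delta(c/2)^n$. For small $\varepsilon$ we also have, for every $0<\rho\le r/2$,
$$|D\hat v-P(-\varepsilon\log\rho)|\le\delta\quad\text{on the annulus }T_\rho=\{2\theta\rho\le|x|<2\rho\}.\tag{11}$$

*Claim: every $t$-set $V$ of $\hat v$ that meets $B(0,r/2)$ satisfies $|V\cap G|\ge2\eta|G|$.*

We may assume $V$ is connected. Let $w$ be a competitor and put $\phi=\hat v-w$. By (8) and (11), for each $\rho$ there is a unit matrix $N_\rho$ with $N_\rho:D\phi\ge\delta$ a.e. in $V\cap T_\rho$. So if $z\in\overline V$ and $|z|=\rho\in(0,r/2]$, Lemma 6 on $B(z,\rho/2)$ shows that $V\cap T_\rho$ contains a ball of radius $c\rho/2$.

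Suppose $V\subset B(0,r/2)$, and take $\rho=\max_{\overline V}|x|$. Since $\phi$ has compact support,
$$0=\int N_\rho:D\phi\ \ge\ \delta\,|B(0,c\rho/2)|-2\Lambda\,|B(0,2\theta\rho)|>0,$$
which is absurd. Hence the connected set $V$ contains a point $z$ with $|z|=r/2$. So $V\cap G$ contains a ball of radius $cr/4$, which proves the claim.

Apply Proposition 9 to $\hat v$, with the neighbourhood $B(0,r/4)$, to obtain $v_j\to\hat v$. Suppose (10) fails for infinitely many $v_j$, with $t$-sets $V_j$. Each $V_j$ contains a ball of radius $r_0$ in $B(0,r/4)$. By Lemma 5, $\hat v$ then has a $t$-set $V$ that meets $B(0,r/4)$ and satisfies $|V\cap G|\le\eta|G|$. This contradicts the claim. So $v'=v_j$ works for all large $j$. ∎

## 8. Proof of Theorem 3

Let $\mathcal X$ be the closure of $S$ in $\mathcal A$. It is a nonempty compact metrisable subset of $Y$. Call a ball *rational* if its centre and radius are rational.

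Fix a rational $t\in(0,K)$, and rational balls $B_0,B_1\Subset C$ and $B_2\subset B_0$. Let $t'$ and $\eta=\eta(t,B_0)$ be as in Section 7, and put $t''=(t'+K)/2$. Let $\mathcal N$ be the set of $v\in\mathcal X$ such that

1. $\int_{B_2}H(x,Dv)\,dx>t''|B_2|$, and
2. $v$ has a $t$-set $V\supset B_1$ with $|V\cap B_2|\le\frac\eta2|B_2|$.

*The set $\mathcal N$ is nowhere dense in $\mathcal X$.* The first condition is open by (F2), and the second is closed by Lemma 5. So it suffices to show that $\mathcal N$ has empty interior.

Suppose not. Then the interior contains some $v\in S$. By the first condition and the bound $H(x,Dv)\le K$, the open set $\{x\in B_2:H(x,Dv(x))>t'\}$ has measure greater than $|B_2|/2$. Let $p$ be the centre of $B_1$. By Vitali's covering theorem there are balls $G_1,\dots,G_q$ satisfying (9), with disjoint closures in $B_2\setminus\{p\}$, such that $\sum|G_i|>|B_2|/2$.

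Apply Proposition 10 successively for $i=1,\dots,q$, each time to the map produced by the previous step, with
$$G=G_i,\qquad B=B_1,\qquad C'=C\setminus\bigcup_{j>i}\overline{G_j}.$$
The set $C'$ is connected by (F4). Step $i$ does not alter the map on the later balls, so (9) remains true there. By Lemma 5, property (10) is an open condition on the map. We can therefore make each perturbation so small that the map stays in the interior of $\mathcal N$ and (10) persists for the earlier balls.

For the final map, every $t$-set $V\supset B_1$ satisfies
$$|V\cap B_2|>\eta\sum_i|G_i|>\tfrac\eta2|B_2|.$$
This contradicts the second condition. Hence $\mathcal N$ is nowhere dense.

There are countably many sets $\mathcal N$. By Baire's theorem, some $u^*\in\mathcal X$ lies in none of them. Suppose $u^*$ has a nonempty $t$-set $V\subset C$ with $t<K$, and let $w$ be a competitor. We may assume $t$ is rational and positive. We claim that
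$$H(x,Du^*(x))\le t''\quad\text{for a.e. }x\in C\setminus V.\tag{12}$$

If not, there is $x\in C$ at which $V$ has density $0$, and which is a Lebesgue point of $H(\cdot,Du^*)$ with value greater than $t''$. Choose rational balls $B_1\Subset V$ and $B_0\Subset C$ with $x\in B_0$. This fixes $\eta$. Both conditions defining $\mathcal N$ then hold for $u^*$ and every small enough rational ball $B_2\ni x$. This contradicts the choice of $u^*$, and proves (12).

Since $Dw=Du^*$ a.e. outside $V$, inequality (12) gives $E(w,C)\le t''<K$. But $w\in\mathcal A$ and $w=u$ outside $C$, which contradicts the definition of $K$. This proves Theorem 3, and with it Theorem 1. ∎
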